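\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{thm}{Theorem}
\newtheorem*{theo}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newenvironment{defin}{\medskip\noindent{\sc Definition}.}{\goodbreak\medskip}
\newenvironment{nota}{\medskip\noindent{\sc Notations}.}{\goodbreak\medskip}
\newenvironment{remk}{\medskip\noindent{\sc Remark}.}{\goodbreak\medskip}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Oc}{\mathcal O}
\newcommand{\Rc}{\mathcal R}
\newcommand{\Nc}{\mathcal N}
\newcommand{\Zc}{\mathcal Z}
\newcommand{\Lc}{\mathcal L}
\newcommand{\Mc}{\mathcal M}
\newcommand{\Yc}{\mathcal Y}
\newcommand{\Sb}{\mathbb S}
\newcommand{\g}{\mathfrak g}
\newcommand{\x}{\mathsf x}
\newcommand{\kk}{\mathsf k}
\newcommand{\tp}{{}^t\!}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}
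\title{Hyperbolic rank rigidity without curvature bounds: the Green bundles along totally geodesic planes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the complete Riemannian manifolds of finite volume in which every geodesic $\gamma$ carries a non-zero parallel field $w$ with $R(w,\dot\gamma)\dot\gamma=-w$. We prove that they are locally symmetric and negatively curved. Nothing is assumed about the sectional curvature or about conjugate points, and an open set of such geodesics is enough.
\end{abstract}
\tableofcontents

\section{Introduction}

This article determines the manifolds of finite volume in which every geodesic lies, at least infinitesimally, in a totally geodesic hyperbolic plane.

Let $M$ be a smooth, complete and connected Riemannian manifold of dimension $n\geq2$. For a unit vector $v$ with geodesic $\gamma$, let $E(v)\subset v^\perp$ be the space of the vectors whose parallel translate $w(t)$ satisfies
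$$R(w(t),\dot\gamma(t))\dot\gamma(t)=-w(t)\qquad\text{for all }t\in\R.$$
This means that $e^{\pm t}w(t)$ are Jacobi fields. We say that $M$ has {\em higher hyperbolic rank} if $E(v)\neq0$ for every $v$. The negatively curved locally symmetric spaces have this property after rescaling. The value $-1$ may then be the minimum or the maximum of the curvature.

The converse has been proved for closed manifolds under various curvature assumptions:
\begin{enumerate}
\item[--] by U.~Hamenst\"adt \cite{Ha} if $\sec\leq-1$;
\item[--] by D.~Constantine \cite{Cs} in non-positive curvature, if $n$ is odd or if the curvature is $(0.93)^2$-pinched;
\item[--] by C.~Connell, T.~Nguyen and R.~Spatzier \cite{CNS1} if $-1\leq\sec\leq-\frac14$. They conjecture that $\sec\geq-1$ suffices, and obtain local rigidity results in \cite{CNS2}.
\end{enumerate}
With no curvature assumption, S.~Lin \cite{Li} treated the three-manifolds of finite volume. The conjecture that {\em all} the closed manifolds of higher hyperbolic rank are locally symmetric is stated in \cite{Ng}. We prove it in a stronger form.

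\begin{thm}\label{main}
Let $M$ be complete, connected and of finite volume. If $E(v)\neq0$ on a non-empty open set of unit vectors, then the universal cover of $M$ is a symmetric space of negative curvature.
\end{thm}

\begin{cor}\label{coro}
A complete connected manifold of finite volume is locally symmetric and negatively curved in each of the following cases:
\begin{enumerate}
\item every geodesic lies in an immersed totally geodesic surface of curvature $-1$;
\item every geodesic has a non-zero Jacobi field $Y$ such that $R(Y,\dot\gamma)\dot\gamma=-Y$.
\end{enumerate}
\end{cor}

If $-1$ is an upper or a lower bound of the curvature, the equation in the second case is equivalent, for a normal field, to $\sec(Y,\dot\gamma)=-1$. This is the definition used in \cite{Ha,CNS1}. When $-1$ is not extremal, that condition is weaker than ours, and we do not treat it. Some finiteness assumption is necessary, by the examples of \cite{Co,LS}.

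One step of the proof uses a fact recalled by M.-C.~Arnaud \cite{Ar}: for a symplectic dynamics that twists the vertical, hyperbolicity can be read on the sign of a quadratic form, the height between the two Green bundles. Along a totally geodesic plane we find a whole circle of symplectic forms, one for each direction of the plane, and the vertical is Lagrangian for all of them. This circle joins $\omega$ to $-\omega$, so every index or signature that it preserves must vanish. We compare this vanishing with the positivity given by the twist and by the height. This excludes conjugate points, then zero exponents, and then invariant tensors of odd order (section~\ref{sec3}). It follows that the space of totally geodesic leaves is locally symmetric (section~\ref{sec4}). In section~\ref{sec5} we deduce that the Jacobi operators are parallel. The last case requires an exact formula for the Green bundles and Zak's theorem on tangencies.

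Several other ideas are borrowed. The smoothness of $E$ is obtained as in \cite{CNS1}. Great circle foliations of the tangent spheres appear in rank rigidity in \cite{SSS}, and they are related to holomorphic curves in \cite{GG}. Lemma~\ref{closing} is a form of Furstenberg's argument for the Borel density theorem (see \cite{Zi}). Invariant connections were introduced in the rigidity of geodesic flows in \cite{Ka} (see also \cite{BFL}).

\section{Some results about the parallel fields}\label{sec2}

\begin{nota}
From now on $M$ satisfies the hypotheses of theorem~\ref{main}. All the projections onto $M$ are denoted by $\pi$, and a dot is a covariant derivative along a geodesic. With $R(X,Y)=[\nabla_X,\nabla_Y]-\nabla_{[X,Y]}$, we put
$$R^0(X,Y)Z=R(X,Y)Z+\la Y,Z\ra X-\la X,Z\ra Y,\qquad \Rc=R^0(\cdot,v)v.$$
The normal Jacobi fields satisfy $\ddot Y=Y-\Rc Y$. Their symplectic form is $\omega(Y,Z)=\la Y,\dot Z\ra-\la\dot Y,Z\ra$. ``Recurrent'' means recurrent in both directions of time. Almost every unit vector is recurrent.
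\end{nota}

We start from a non-empty invariant open set on which $E\neq0$. Let $\Oc$ be its subset where $\dim E$ takes its least value $k$. For $v_0\in\Oc$ and $t_0$ large, $E(v_0)$ is the kernel of $\int_{-t_0}^{t_0}\Rc(t)^2dt$ on $v_0^\perp$. Near $v_0$, this kernel contains $E$ and has dimension at most $k$. Hence $\Oc$ is open and invariant, and $E$ is a smooth bundle over it. We write
$$L=\R v\oplus E(v),\qquad \nu=L^\perp,\qquad m=\dim\nu.$$

\subsection{The derivatives of $E$}

Consider a variation $(v_s,w_s)$, where $w_s\in E(v_s)$ is extended as a parallel field, and assume that its Jacobi field $Y$ is normal. The $\nu$-component $Y^\#$ of $\nabla_sw$ depends only on $w$, $Y$ and $\dot Y$. We write $Y^\#=B_w\dot Y+C_wY$, where $B_w,C_w:v^\perp\to\nu$ are linear in $w$. As $w_s$ is parallel,
\begin{equation}\label{sharp}
\tfrac d{dt}Y^\#=(R(v,Y)w)^\nu=(R^0(v,Y)w)^\nu .
\end{equation}
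Comparing the coefficients of $\dot Y$ and $Y$, we obtain
\begin{equation}\label{ode}
Y^\#=B_w\dot Y-\dot B_wY,\qquad \ddot B_w=B_w-B_w\Rc-(R^0(v,\cdot)w)^\nu .
\end{equation}

\begin{lemma}\label{lemI}
For parallel fields $w,w'\in E$, put $I=I(w,w')=B_ww'$ and $\rho=R^0(v,w')w$. Then:
\begin{enumerate}
\item $I$ and $\rho$ are skew-symmetric in $w,w'$, and
$$R^0(w,w')v=2\rho,\qquad \Rc I=-3\rho,\qquad \ddot I=I-\rho;$$
\item $\dot I$ is a Jacobi field;
\item for every variation as above, $\chi_{w'}=2\la\nabla_sw,w'\ra-\la I,\dot Y\ra+\la\dot I,Y\ra$ does not depend on $t$.
\end{enumerate}
\end{lemma}

\begin{proof}
1. The function $\la R^0(w,v)v,w\ra$ and its partial derivative in $w$ vanish on the bundle $E$. Hence its partial derivative in $v$ vanishes there too, i.e. $R^0(v,w)w=0$. So $\rho$ is skew, and the Bianchi identity gives $R^0(w,w')v=2\rho$. We differentiate $R^0(w,v)v=0$ when $v$ moves in its tangent sphere in the direction $w'$. This gives $\Rc I+2\rho+\rho=0$. The equation $\ddot I=I-\rho$ is contained in (\ref{ode}).

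The symmetric part $I_0$ of $I$ then satisfies $\ddot I_0=I_0$, and the continuous function $f=\|I_0\|^2$ satisfies $\ddot f\geq2f$. A convex function is constant along a recurrent orbit. Hence $f=0$.

2. In a flow box, choose sections $w,w'$ of $E$ that are parallel along the orbits. The vector fields defined by $(Y,\dot Y)=(w,w)$ and $(Y,\dot Y)=(w',-w')$ are multiplied by $e^t$ and $e^{-t}$ by the flow. Their bracket is invariant, so it projects to a Jacobi field. By (\ref{ode}), the $\nu$-component of this field is $(-I+\dot I)-(-I-\dot I)=2\dot I$.

3. The derivative of $\la\nabla_sw,w'\ra$ is $\la R(w,w')v,Y\ra=2\la\rho,Y\ra$. That of $\la I,\dot Y\ra-\la\dot I,Y\ra$ is $\la I-\Rc I-\ddot I,Y\ra=4\la\rho,Y\ra$.
\end{proof}

\subsection{The leaves and their symplectic forms}\label{subleaves}

Let $\Zc_l$ be the manifold of the orthonormal frames $(v,w_1,\dots,w_l)$ with $v\in\Oc$ and $w_i\in E(v)$. We write $w=w_1$. We use $\Zc_l$ in two cases: $l=1$, or $l=k$ when $I=0$ on $\Oc$. Parallel transport along $v$ defines a flow $(a_t)$ on $\Zc_l$, with generator $X$. It preserves a finite smooth measure.

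In both cases $I$ and $\dot I$ vanish on the span of the $w_i$. By (\ref{ode}), the infinitesimal rotations of the frame and the parallel transports along its vectors are tangent to $\Zc_l$. So $R^0(u',u)u=0$ for all $u,u'$ in the span of the frame, and $R^0$ vanishes on the triples of such vectors. These vector fields therefore define an action of $\g=\mathfrak{so}(l+1,1)$. Its local orbits consist of frames of totally geodesic submanifolds of curvature $-1$, which we call the {\em leaves}. We write $\g=\mathfrak p\oplus[\mathfrak p,\mathfrak p]$ and identify $\mathfrak p$ with the span of the frame.

For frame vectors $u,u'$, consider the 1-forms $\la u,d\pi\ra$ and $\la u',\nabla u\ra$. Their span is invariant under the rotations. It is invariant under $X$ too, because $\Rc w_i=0$ and $R(w_i,w_j)v=0$. On the orbits they give the Maurer--Cartan form. Identifying $\g$ with its dual, we get an equivariant linear family $(\lambda_\xi)_{\xi\in\g}$ with
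\begin{equation}\label{lambda}
\lambda_u=\la u,d\pi\ra,\qquad \lambda_{[u,u']}=\pm\la u',\nabla u\ra\qquad(u,u'\text{ frame vectors}).
\end{equation}
The sign is universal and plays no role.

\begin{nota}
The common kernel $\Nc$ of the $\lambda_\xi$ is a $\g$-invariant complement to the orbits. We put $\omega_\xi=-d\lambda_\xi|_\Nc$. The {\em vertical} is $V=\Nc\cap\ker d\pi$. It is isotropic for $\omega_u$, $u\in\mathfrak p$.

The kernel $K\subset V$ of $\omega_v$ consists of the variations that fix $v$, and $K=0$ if $l=k$. The quotient $(\Nc/K,\omega_v)$ is the space of the Jacobi fields orthogonal to the frame, with the form $\omega$. The subspace $V/K$ is Lagrangian.

We denote by $r_s$ the rotation of angle $s$ in the plane $(v,w)$, and by $\mathfrak{sl}_2\subset\g$ the subalgebra generated by $X$ and these rotations.
\end{nota}

There is a flow-invariant quadratic form $\chi\geq0$ on $\Nc$ that is definite on $K$. For $l=1$, take the sum of the $\chi_{w'}^2$ over an orthonormal basis of $E$. For $l=k$, take $\chi=0$.

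\section{The Green bundles and the circle of symplectic forms}\label{sec3}

\subsection{Finite tensors}

\begin{defin}
A smooth tensor field $\tau$ of the bundle $\Nc$, defined on a flow-invariant open subset of $\Zc_l$, is {\em finite} if $a_t^*\tau$ is a Laurent polynomial in $e^t$. In other words, it is a finite sum of eigenvectors of $X$ with integer eigenvalues.
\end{defin}

The $\omega_\xi$ and $\chi$ are finite. Products, contractions and derivatives along $\g$ of finite tensors are finite.

\begin{lemma}
A finite function is flow-invariant. A finite tensor generates a finite-dimensional $\mathfrak{sl}_2$-module.
\end{lemma}

\begin{proof}
At a recurrent point, the non-zero values of eigenvectors with distinct eigenvalues are linearly independent. Indeed, the coefficients of a minimal relation would vary exponentially along the orbit, whereas they must return close to their initial values. This gives the first claim. It also shows that the raising and lowering operators are nilpotent on eigenvectors, with order bounded by the rank of the tensor bundle. The second claim follows.
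\end{proof}

Let $\Mc$ be a finite-dimensional $\mathfrak{sl}_2$-module of finite tensors that contains $\chi$ and the $\omega_\xi$. The group $SL_2(\R)$ acts on $\Mc$, extending the pull-backs by $a_t$ and $r_s$, and $-1$ acts trivially. For a point $z$, consider the real algebraic group
$$\Sb_z=\{(A,g)\in GL(\Nc_z)\times SL_2(\R)\ :\ A^*(\tau(z))=(g^*\tau)(z)\text{ for all }\tau\in\Mc\}.$$
We denote by $H$ the kernel of its projection to $SL_2(\R)$.

\begin{lemma}\label{closing}
For almost every $z$, the projection $\Sb_z\to SL_2(\R)$ is onto. Moreover, there are $t_i\to+\infty$ and $(\Phi_i,a_{t_i})\in\Sb_z$ such that $a_{t_i}z\to z$ and $Da_{t_i}\circ\Phi_i^{-1}$ tends to the identity of $\Nc_z$.
\end{lemma}

\begin{proof}
Let $a_{t_i}z\to z$, and trivialize $\Nc$ near $z$. The evaluation map of $\Mc$ at $a_{t_i}z$ is the image of the evaluation map at $z$ under $(Da_{t_i},a_{t_i})$, and it converges to it. The orbits of a real algebraic group are locally closed, so its orbit maps are open onto their images. We apply this to the product of $GL(\Nc_z)$ and the diagonal group. Thus $(Da_{t_i},a_{t_i})$ is the product of an element close to the identity and an element of $\Sb_z$ above the diagonal group. A small change of $t_i$ gives the second claim.

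The image of $\Sb_z$ is a semi-algebraic subgroup containing $a_{t_i}$, so it contains every $a_t$. By Fubini's theorem, for almost every $z$ some $r_sz$ with $s\neq0$ small is recurrent too. The image then also contains $r_s^{-1}a_tr_s$, and these two subgroups generate $SL_2(\R)$.
\end{proof}

At such a point, Levi's theorem lifts $SL_2(\R)$ to $\Sb_z$. In particular, the forms
$$\omega_s=\cos s\ \omega_v+\sin s\ \omega_w$$
are the pull-backs of $\omega_0=\omega_v$ by a continuous family of maps of determinant $1$. They have the same rank, and $\omega_\pi=-\omega_0$.

\subsection{Hyperbolicity}

\begin{prop}\label{green}
Let $z$ be as in lemma~\ref{closing}, and let $\Phi=\Phi_i$ with $i$ large. Then $\Phi$ is hyperbolic on $\Nc_z/K$. If $Y=Y_++Y_-$ is the decomposition along its unstable and stable spaces $G_+$ and $G_-$, the quadratic form $Q(Y)=\omega(Y_-,Y_+)$ is definite on $V/K$.
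\end{prop}

\begin{proof}
We write $t_*=t_i$, and we use the same letter for a subspace containing $K$ and for its image in $\Nc_z/K$. The curve of Lagrangian subspaces $V_t=(Da_t)^{-1}V(a_tz)$ is {\em monotone}: its velocity is a definite quadratic form, of constant sign. This is the twist property.

We deform $Da_t$ near $t=t_*$, on an interval of fixed length, by a $C^1$-small symplectic path, so that it ends at $\Phi$. We obtain a monotone curve $V'_t$ from $V$ to $\Phi^{-1}V$. We extend it by $V'_{t+t_*}=\Phi^{-1}V'_t$.

\medskip
{\em Step 1: there are no conjugate points.} For a path of Lagrangian subspaces, let $\theta$ be the change of the argument of $\det^2$. For a monotone path, $|\theta|/2\pi$ counts the crossings with a fixed Lagrangian subspace, up to a bounded error \cite{Arn}.

Let $\Lc$ be the compact real algebraic set of the subspaces of $\Nc_z$ of dimension $\dim V$ that are isotropic for $\omega_v$ and $\omega_w$. They are maximal isotropic for every $\omega_s$. The Maslov index of a loop in $\Lc$ with respect to $\omega_s$ does not depend on $s$, and changes sign between $s=0$ and $s=\pi$. So it vanishes, and $\theta$ is bounded on the set of all the paths in $\Lc$.

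Let $(\x,X)$ be a lift of $X$ to the Lie algebra of $\Sb_z$, with $\x$ diagonalizable over $\R$. Then $\theta$ is uniformly bounded on the paths $t\mapsto e^{-t\x}\Lambda$, with $\Lambda$ Lagrangian. Indeed, the determinant is then a sum of exponentials with fixed real exponents.

Now $e^{t\x}V_t\in\Lc$. The subspace $\Phi V_{t_*}\in\Lc$ is close to $V$, so a small path in $\Lc$ joins it to $V$. Moreover $H$ preserves $\Lc$, is normalized by $e^{t\x}$, and contains $e^{jt_*\x}\Phi^{-j}$ for every integer $j$. Hence the path $e^{t\x}V'_t$, $0\leq t\leq jt_*$, is homotopic with fixed ends to a path in $\Lc$. It follows that $\theta(V'|_{[0,jt_*]})$ is bounded.

So $V'_t$ is transverse to $V$ for large $t$. It is then a strictly monotone curve of symmetric matrices, and its points are pairwise transverse. By periodicity, all the $V'_t$ are pairwise transverse.

The usual monotonicity argument (see \cite{Ar,CI}) now gives the Green bundles $G_\pm=\lim_{j\to+\infty}\Phi^{\pm j}V$. They are Lagrangian, invariant and transverse to every $V'_t$, and the height of $G_+$ above $G_-$ is semi-definite. In the splitting $G_+\oplus V$ we have
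$$\Phi^j=\begin{pmatrix}A^j&A^jC_j\\0&\tp A^{-j}\end{pmatrix},\qquad C_j=\sum_{h=0}^{j-1}A^{-h}C_1\,\tp A^{-h},$$
and $C_1$ is definite by monotonicity.

\medskip
{\em Step 2: there are no zero exponents.} Let $\mathsf n$ be the logarithm of the unipotent part of $\Phi$ on $\Nc_z$. It belongs to the Lie algebra of $H$, so it preserves $\omega_s$ and $(r_s^*\chi)(z)$. The last form is semi-definite, and definite on $\ker\omega_s$. Since $\mathsf n$ is nilpotent, its image lies in the kernel of this form, and so meets $\ker\omega_s$ trivially. For odd $d$, the symmetric forms $\omega_s(\mathsf n^d\cdot,\cdot)$ thus have constant rank. Comparing $s=0$ and $s=\pi$, we see that {\em their signature is zero}.

Assume that $\Phi$ has eigenvalues of modulus $1$ on $\Nc_z/K$. The hyperbolic part does not contribute to the signature of $\omega(\mathsf n^d\cdot,\cdot)$, because the stable and unstable spaces are isotropic for this form. The central part is isomorphic to the symplectic reduction by the hyperbolic part of $A$. So we may assume that all the eigenvalues of $A$ have modulus $1$; the matrix $C_1$ is still definite.

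Write $\mathsf n=\left(\begin{smallmatrix}\mathsf a&\mathsf b\\0&-\tp\mathsf a\end{smallmatrix}\right)$, and let $r\geq0$ be the largest integer with $\mathsf a^r\neq0$. The sum above shows that $\|C_j\|$ has the order of $j^{2r+1}$. The powers of the semisimple part of $\Phi$ are bounded and block triangular, so
$$C_j=\int_0^je^{-t\mathsf a}\,\mathsf b\,e^{-t\,\tp\mathsf a}dt+O(j^{2r})=\frac{j^{2r+1}}{(2r+1)(r!)^2}\,\mathsf a^r\mathsf b\,\tp\mathsf a^r+O(j^{2r}).$$
Hence $\mathsf a^r\mathsf b\,\tp\mathsf a^r$ is semi-definite and non-zero. Up to sign, it is the only non-zero block of $\mathsf n^{2r+1}$. This contradicts the vanishing of the signature.

\medskip
{\em Step 3: the height.} The subspace $\Phi^jV$ is the graph of $\sum_{h=1}^jA^hC_1\,\tp A^h$ over $V$, and it tends to $G_+$. So $A$ has no eigenvalue of modulus less than $1$, and $G_+$ is the unstable space. Likewise $G_-$ is the stable space. They are transverse, so their relative height is definite. Up to sign, $Q|_V$ is the inverse of this height.
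\end{proof}

\begin{prop}\label{reduce}
After rescaling the metric and choosing $\Oc$ and $E$ again, we may assume that $I=0$.
\end{prop}

\begin{proof}
By lemma~\ref{lemI}, the sum of the $\omega(\dot I(w_i,w_j),\cdot)^2$ over an orthonormal basis of $E$ is a flow-invariant semi-definite form on $\Nc/K$ over $\Zc_1$. We include it in $\Mc$. At almost every point it is preserved by a hyperbolic map, so it vanishes. Hence $\dot I=0$, $\rho=I$ and $R(I,v)v=-4I$.

If $I$ is not identically zero, the geodesics of the invariant open set $\{I\neq0\}$ carry parallel eigenfields with eigenvalue $-4$. We rescale and start again inside this set. Each step produces a new eigenvalue of the Jacobi operator, so the process stops.
\end{proof}

\subsection{The tensors of odd order}

From now on $I=0$ and we work on $\Zc_k$. Our goal is to show that $\dot\Rc=0$, so we assume that $m>0$. Now $\Nc=\{(Y,\dot Y)\in\nu\oplus\nu\}$, and $B=B_w$ is an endomorphism of $\nu$. By (\ref{ode}) and (\ref{lambda}),
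\begin{equation}\label{T}
\omega_w(Y,Z)=\la Y,Z^\#\ra-\la Y^\#,Z\ra=\omega(Y,TZ),\qquad
T=\begin{pmatrix}\tp B&0\\-\dot J&B\end{pmatrix},
\end{equation}
where $J=B-\tp B$. By equivariance, $a_t^*T=e^tT_++e^{-t}T_-$, and $T_\pm$ are self-adjoint for $\omega$. They are nilpotent, because the traces of their powers are finite functions with non-zero eigenvalue. The observation after lemma~\ref{closing} gives $\det(\cos s+T\sin s)=1$, almost everywhere and then everywhere. Hence {\em the eigenvalues of $T$ and of $B$ are $\pm i$}.

\begin{prop}\label{odd}
Every finite tensor of odd order vanishes.
\end{prop}

\begin{proof}
We include the tensor in $\Mc$ and take $z$ and $\Phi$ as in proposition~\ref{green}. The hyperbolic part of $(\Phi,a_{t_*})$ lies in a reductive Levi subgroup of $\Sb_z$ \cite{Mos}. So we can choose the lift of $SL_2(\R)$ in such a way that the hyperbolic part of $\Phi$ is $e^{t_*(\x+\mu)}$. Here $\x$ is the lift of $X$, and $\mu$ is an element of the Lie algebra of $H$ that is diagonalizable over $\R$ and commutes with the lift. Thus $\mu$ commutes with $T$, and $T_\pm$ shift the eigenvalues of $\x$ by one.

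Write $\Nc_z=\Nc'\oplus\Nc''$, where the eigenvalues of $\x$ are in $\mathbb Z$ on $\Nc'$ and in $\frac12+\mathbb Z$ on $\Nc''$. It is enough to prove that $\Nc'=0$. Then $(-\mathrm{Id},-1)\in\Sb_z$, and the tensor vanishes at $z$.

Assume that $\Nc'\neq0$. Every non-zero $\mathfrak{sl}_2$-submodule of $\Nc'$ meets $\ker\x$. As $\Phi$ is hyperbolic, $\mu$ is invertible on $\Nc'$. Its positive and negative spaces $\Nc_>$ and $\Nc_<$ are Lagrangian in $\Nc'$ and invariant under $T$. On $\Nc_>$ the spectrum of $\x$ is symmetric and contains $0$. Therefore
\begin{equation}\label{unbal}
\dim(G_+\cap\Nc_>)>\dim(G_-\cap\Nc_>)=\dim(G_+\cap\Nc_<).
\end{equation}

We now eliminate $\Nc''$. On this space, $\kappa=(-1)^{\x-1/2}$ anticommutes with $T$ and changes the signs of $\omega$ and $Q$. Let $\mathcal V$ be the space of the pairs $(Y,Z)\in V\oplus V$ with $Y''=\kappa Z''$. Its dimension is at least $\dim\Nc'$, and on it $Q(Y')+Q(Z')=Q(Y)+Q(Z)$ is definite. So $\mathcal V$ embeds in $\Nc'\oplus\Nc'$ as a Lagrangian subspace on which $Q$ is definite. It is invariant under $\tilde T=T\oplus(-T)$.

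Consider the quadratic form $q(y)=\omega(y_<,y_>)$ on $\mathcal V$. The map $\tilde T$ is self-adjoint for $q$ and has no real eigenvalue. So the forms $q(\cdot,(\cos s+\tilde T\sin s)\cdot)$ have constant rank, and $q$ has signature zero.

On the other hand, $\mathcal V$ is the graph of a definite symmetric map $b$ from the unstable space of $\Nc'\oplus\Nc'$ to its dual, the stable space. Up to sign, $q(x+bx)=b(x_>,x_>)-b(x_<,x_<)$. By (\ref{unbal}) its signature is not zero, a contradiction.
\end{proof}

\section{The space of leaves is locally symmetric}\label{sec4}

We denote by $\Yc$ a local space of $\g$-orbits in $\Zc_k$, so that $\Nc$ is the pull-back of $T\Yc$. A tangent vector to $\Yc$ at a leaf is a normal field along this leaf, which is a Jacobi field along each of its geodesics. For such a field, $Y^\#=\nabla_wY$.

\begin{prop}\label{triple}
Near almost every point of $\Zc_k$, there is a torsion-free connection $D$ on $\Yc$, with curvature $\hat R$, that has the following properties.
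\begin{enumerate}
\item The finite tensors are parallel in the directions of $\Nc$.
\item If $\mathfrak s$ is the span of the $\hat R(Y,Z)$ at a point $z$, then $\g'=\mathfrak s\oplus\Nc_z$, with $[Y,Z]=-\hat R(Y,Z)$, is a semisimple Lie algebra.
\item There are an isomorphism $\varrho$ from $\g$ onto an ideal of $\mathfrak s$, and a parallel non-degenerate symmetric form $\kk$ on $T\Yc$, such that
$$\omega_\xi(Y,Z)=\kk(Y,\varrho(\xi)Z)\qquad(\xi\in\g).$$
\end{enumerate}
\end{prop}

\begin{proof}
We first look for a non-degenerate symmetric finite form. At a given point, consider the complex algebra generated by $T_\pm$, with the involution given by the $\omega$-adjoint. Its quotient by its radical is a product of matrix algebras. In each factor $T=T_++T_-$ has trace zero and eigenvalues $\pm i$, so the size of the factor is even. A matrix algebra of even size with an involution contains an invertible skew-adjoint element, and so does a pair of exchanged factors. Hence some real polynomial $A$ in $T_\pm$ is skew-adjoint everywhere and invertible at our point. The function $\det A$ is flow-invariant. Where it is not zero, the symmetric form $\kk_0=\omega(A\cdot,\cdot)$ and its inverse are finite.

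Koszul's formula for $\kk_0$, with the brackets projected onto $\Nc$, defines a derivative $D$ in the directions of $\Nc$. This construction commutes with pull-backs and is polynomial in the jets of $\kk_0$ and of its inverse. So $D\tau$ is finite when $\tau$ is finite. One of these two tensors has odd order, hence $D\tau=0$ by proposition~\ref{odd}. In particular the derivatives of $\kk_0$ along $\g$ are parallel. By the variation formula for a Levi-Civita connection, $D$ is $\g$-invariant. It descends to a torsion-free connection on $\Yc$. Its curvature is invariant, hence finite, hence parallel. So $\g'$ is a Lie algebra, by Cartan's construction.

At almost every $z$, the space $\{\xi:\omega_\xi(z)=0\}$ is invariant under the $\mathfrak{sl}_2$ of almost every plane $(v,w)$, by lemma~\ref{closing}. It is thus a proper ideal of the simple algebra $\g$, so it is zero. This remains true near $z$. Let $\Omega(Y,Z)\in\g$ be the element whose components are the $\omega_\xi(Y,Z)$. The values of $\Omega$ span $\g$. Up to sign, $\Omega(Y,Z)$ is the component along the orbits of the bracket of two sections $Y,Z$ of $\Nc$. Since $D\omega_\xi=0$, the Ricci identity shows that $\hat R(Y,Z)$ acts on the $\omega_\xi(z)$ as $\pm\Omega(Y,Z)$ does. We obtain a surjective homomorphism $p:\mathfrak s\to\g$ with $p[Y,Z]=\pm\Omega(Y,Z)$.

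The radical $\mathfrak r$ of $\g'$ is the sum of its intersections with $\mathfrak s$ and $\Nc_z$, and $p(\mathfrak r\cap\mathfrak s)=0$. If $Y\in\mathfrak r\cap\Nc_z$, then $\Omega(Y,\cdot)=0$, so $Y=0$. Thus $\mathfrak r\subset\mathfrak s$ acts trivially on $\Nc_z$, and $\mathfrak r=0$.

The fixed algebra $\mathfrak s$ of an involution of $\g'$ is reductive. So $\mathfrak s=\varrho(\g)\oplus\ker p$, where $\varrho$ is a section of $p$. These two ideals are orthogonal for the Killing form of $\g'$. On $\varrho(\g)$ this form is the trace form of a real representation, hence a non-zero multiple of the Killing form of $\g$. Its invariance now gives the third claim, where $\kk$ is a constant multiple of its restriction to $\Nc_z$.
\end{proof}

\section{The Jacobi operators are parallel}\label{sec5}

\subsection{The case $k\geq2$}

We put $B_v=\mathrm{Id}$, so that $B_u$ is defined and linear for $u\in L$. For $Y\in V$ we have $\nabla_uY=B_u\dot Y$.

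\begin{lemma}\label{theta}
If $k\geq2$ and $\tp B_u\Theta B_{u'}$ is symmetric in $u,u'\in L$, then $\Theta=0$.
\end{lemma}

\begin{proof}
We have $\Theta B_w=\tp B_w\Theta$, and then $\Theta[B_w,B_{w'}]=0$. So the $B_w$ act on $\nu/\ker\Theta$ and commute there. A common eigenvector would give a complex valued linear form on $E$ whose square is $-|w|^2$. There is none when $k\geq2$.
\end{proof}

\begin{prop}\label{bigk}
If $k\geq2$, then $\dot\Rc=0$ on $\Oc$.
\end{prop}

\begin{proof}
By continuity, we may work where proposition~\ref{triple} holds. The endomorphism $\varrho(v)$ is flow-invariant and infinitesimally symplectic. In the coordinates $(Y,\dot Y)$ we write
$$\varrho(v)=\begin{pmatrix}\mathsf d&\mathsf a\\ \mathsf c&-\tp\mathsf d\end{pmatrix},\qquad\mathsf a,\mathsf c\text{ symmetric}.$$
By (\ref{T}), $\varrho(u)Z=\varrho(v)(0,B_u\dot Z)$ for $Z\in V$. We compute $\omega_{[u,u']}$ on $V$ in two ways. The identity
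$$\omega_{[u,u']}(Y,Z)=\omega_u(Y,\varrho(u')Z)-\omega_{u'}(Y,\varrho(u)Z)$$
gives the matrix $\tp B_{u'}\mathsf aB_u-\tp B_u\mathsf aB_{u'}$. Formula (\ref{lambda}) gives the same expression with a universal sign $\varepsilon$ in place of $\mathsf a$. By lemma~\ref{theta}, $\mathsf a=\varepsilon\,\mathrm{Id}$.

The flow-invariance says that the derivative of $\varrho(v)$ is its commutator with $\left(\begin{smallmatrix}0&1\\1-\Rc&0\end{smallmatrix}\right)$. The upper right block shows that $\mathsf d$ is skew. The upper left block reads $\dot{\mathsf d}=\mathsf c-\varepsilon(1-\Rc)$; one side is skew and the other is symmetric, so both vanish. The lower left block then gives $\dot\Rc=\varepsilon[\Rc,\mathsf d]$. It remains to show that $\mathsf d=0$.

Along a leaf, we see the verticals $V_x$ as subspaces of one tangent space of $\Yc$. The derivative of $x\mapsto V_x$ in the direction $u$ is $Y\mapsto-\nabla_uY$. Let $\vartheta$ be the 1-form on the leaf that sends $u$ to the image under $\varrho$ of the infinitesimal transvection along $u$. The equality $\mathsf a=\varepsilon\,\mathrm{Id}$ says that $V$ is parallel for the connection $d+\varepsilon\vartheta$. We have $d\vartheta(u,u')=\pm2[\vartheta(u),\vartheta(u')]$, so the curvature of this connection is a non-zero multiple of $\varrho([u,u'])$. Hence $\varrho([\mathfrak p,\mathfrak p])$ preserves $V$.

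As the $\omega_u$ vanish on $V$, it follows that $\kk(Y,\varrho(u)\varrho(u'')\varrho(u')Z)$ is symmetric in $u,u',u''$ when $Y,Z\in V$. For $u''=v$ it equals
$$-\omega(\varrho(u)Y,\varrho(u')Z)=-2\la B_u\dot Y,\mathsf dB_{u'}\dot Z\ra.$$
Lemma~\ref{theta} gives $\mathsf d=0$.
\end{proof}

\subsection{The case $k=1$: exclusion of $G_2$}

The scalar product is extended complex bilinearly, and $\perp$ refers to this extension. In the rest of section~\ref{sec5}, $z$ denotes the complex vector $v-iw$.

\begin{prop}\label{square}
If $k=1$, then $T_+^2=T_-^2=0$.
\end{prop}

\begin{proof}
Again we work where proposition~\ref{triple} holds. As $\omega_v$ is non-degenerate, $\varrho(v)$ is invertible on $\Nc$. So the eigenvalues of $2\varrho(v)$ on $\Nc$ are odd integers. In $\g'_\C$ the eigenvalues $\pm2$ are therefore simple, and $\varrho(\g)_\C$ is the $\mathfrak{sl}_2$ of a root $\alpha$. The algebra $\g'_\C$ is simple, since any other simple ideal would commute with $\varrho(v)$, lie in $\mathfrak s_\C$, and act trivially on $\Nc$.

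The eigenvalues of $2\varrho(v)$ are Cartan integers. If they are all $\pm1$ on $\Nc$, we are done, because $T_\pm$ shift them by two. Otherwise $\g'_\C$ is of type $G_2$ and $\alpha$ is short. Then $n=6$ and $\Nc_\C=S^3\C^2\otimes W$, where $W$ is the complexification of a real plane and $(\ker p)_\C=\mathfrak{sl}(W)$. We show that this cannot happen.

\medskip
{\em Step 1: the vertical.} Let $e_3,e_1,e_{-1},e_{-3}$ be weight vectors of $S^3\C^2$ for the rotations, with $\bar e_j=e_{-j}$ and $\varrho(z)e_3=0$. Since $\varrho(z)=\varrho(v)(1-iT)$, the eigenspace of $T$ for $-i$ is $e_3\otimes W$. The generalized eigenspace is $\mathrm{span}(e_3,e_{-1})\otimes W$, and it meets $V_\C$ in an invariant plane.

On $V$ the form $\omega_{[v,w]}$ has the matrix $\pm J$. If $\delta=e_3\otimes y$ is an eigenvector in $V_\C$, then $\omega_{[v,w]}(\delta,\bar\delta)=\pm2i|\dot\delta|^2\neq0$. So $y$ is not a multiple of a real vector, and the invariant plane is not $e_3\otimes W$. Thus $V_\C$ is spanned by
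$$\delta=e_3\otimes y,\qquad\eta=e_{-1}\otimes y+e_3\otimes y'$$
and their conjugates, with $y,\bar y$ independent. In particular $\dim\ker(B+i)=1$.

\medskip
{\em Step 2: great 3-spheres.} Fix a point $x\in M$. The fiber of $\Zc_1$ over $x$ is tangent to $V$ and to the rotations. So $D_YZ-D_ZY\in V_\C$ for sections $Y,Z$ of $V_\C$. The $\varrho(\xi)$ are parallel, hence $D$ acts only on the factor $W$. The pairs $(\delta,\bar\delta)$ and $(\delta,\eta)$ show that $D_{\bar\delta}y$ and $D_\delta y$ are multiples of $y$.

Hence $\delta$, $\bar\delta$ and the rotations span an integrable distribution of real dimension three. Since $dz(\delta)=0$, the map $[z]$ sends an integral manifold onto a holomorphic curve $\Gamma$ of the projective space, with $T^{0,1}\Gamma=\C\delta$. The connection $D$ induces a torsion-free connection on $\Gamma$. It preserves the complex structure and $\omega_{[v,w]}$, which is a multiple of the Fubini--Study form. So it is the Levi-Civita connection. Moreover, $z\mapsto\varrho(z)$ is a parallel embedding of the tautological line bundle.

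The vectors $\delta,\bar\delta$ are root vectors for opposite long roots $\pm\beta$, so $\hat R(\delta,\bar\delta)$ is a multiple of the coroot $\beta^\vee$. This coroot acts by $2$ on $\delta$ and by $\alpha(\beta^\vee)=1$ on $\varrho(z)$. The curvature of $T^{0,1}\Gamma$ is therefore twice that of the tautological bundle. By the Gauss equation, $\Gamma$ is totally geodesic, i.e. contained in a line. The integral manifold is thus open in the unit sphere of the 4-dimensional space
$$\phi(v)=L(v)\oplus\ker(B^2+1).$$

\medskip
{\em Step 3: $\phi$ is rational.} Along a leaf, the map $x\mapsto V_x$ satisfies $\partial_wV=\partial_vV\circ T$, because $\nabla_wY=\nabla_v(TY)$ for $Y\in V$. In an analytic frame of the hyperbolic plane, $T=\varrho(v)^{-1}\varrho(w)$ is analytic. It has no real eigenvalue, so this is an analytic elliptic system, and $V$ is analytic \cite{Mor}.

Along a geodesic, the curve $V_t$ and its velocity determine the scalar products of the Jacobi fields, which are thus analytic. Let $A$ be a locally invertible Lagrangian matrix of Jacobi fields in a parallel frame. It solves $\dot A=\frac12A(\tp AA)^{-1}\frac d{dt}(\tp AA)$. So $A$ and $\Rc$ are analytic in $t$. Therefore $L(v)$ is the common kernel of the operators $(\nabla_v^jR^0)(\cdot,v)v$, $j\geq0$, which are polynomial in $v$. Hence $L$ and $\phi$ agree on an open subset of $T_xM$ with rational maps.

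\medskip
{\em Step 4: the contradiction.} Let $\mathcal S$ be the smooth part of the Zariski closure of the image of $\phi$ in the complex Grassmannian. It is a surface. The variety $\mathcal I=\{(b,u):b\in\mathcal S,\ u\in b\}$ is smooth and irreducible of dimension $6$. Its projection $\Psi$ to $\C^6$ has a rational section, so it is birational. A point $(b,u)$ is critical exactly when the evaluation map
$$\mathrm{ev}_u:T_b\mathcal S\subset\mathrm{Hom}(b,\C^6/b)\longrightarrow\C^6/b$$
is singular. By Zariski's main theorem, the image of each component of the critical divisor has dimension at most $4$.

Let $v$ be real and generic, and $b=\phi(v)$. Then $\mathrm{ev}_v$ is invertible, and $\mathrm{ev}_z=(1-iB)\mathrm{ev}_v$ is singular. By analyticity, the points $(\phi(v),z)$ lie in one component $\mathcal D$ of the critical divisor, and $\mathcal D$ dominates $\mathcal S$. Extend $v\mapsto z$ homogeneously. By step 1, its complexified differential has rank $4$. So these vectors $z$ are Zariski dense in $\Psi(\mathcal D)$, and $\Psi(\mathcal D)$ lies in the cone $\la u,u\ra=0$.

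The fiber of $\mathcal D$ over $b$ is then the null cone of $b$, which is irreducible. Thus $\det\mathrm{ev}_u$ is a non-zero multiple of $\la u,u\ra$ on $b$. But the pull-back of the determinant by a linear map from $\R^4$ to the real $2\times2$ matrices is never definite.
\end{proof}

\subsection{The case $k=1$: a formula for the Green bundles}

\begin{prop}\label{formula}
If $k=1$, then $B^2=-1$ and $J$ is invertible. Put $\Sigma=J^{-1}\dot B$ and $\Delta=(1+\tp BB)^{-1}$. Then $U=\Sigma+\Delta$ and $S=\Sigma-\Delta$ are symmetric, their graphs are invariant under the flow, and
\begin{equation}\label{normal}
R(v,w)|_\nu=\Sigma J\Sigma+B\Delta .
\end{equation}
\end{prop}

\begin{proof}
Let $T'=T_+-T_-$. By (\ref{T}), the value at time $t$ of the Jacobi field $(a_t^*T)Y$ is $\tp BY$. Differentiating, we see that the first row of $T'$ is $(\dot B,-J)$. By proposition~\ref{square}, $TT'+T'T=0$. The upper right block of this identity says that $B^2$ is symmetric. Its only eigenvalue is $-1$, so $B^2=-1$. Then $J=-\tp B(1+\tp BB)$ is invertible, and
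$$J\Delta=-\tp B,\qquad\Delta J=B.$$

The maps $T_\pm$ are self-adjoint, their squares vanish and their sum is invertible. So their kernels are Lagrangian, and they are invariant under the flow. The first row of $2T_\pm$ is $(\tp B\pm\dot B,\mp J)$. Hence $\ker T_-$ is the graph of $U$, and $\ker T_+$ is the graph of $S$.

For $Y\in\ker T_-$ and $Z\in\ker T_+$, the expression $\la Y,Z^\#\ra-\la Y^\#,Z\ra$ vanishes for all $t$. We differentiate it, using (\ref{sharp}) and the Bianchi identity:
$$\la R(v,w)Y,Z\ra=\la\dot Y,Z^\#\ra-\la Y^\#,\dot Z\ra.$$
Here $Y^\#=\tp B(U-1)Y$ and $Z^\#=\tp B(S+1)Z$. So $R(v,w)|_\nu=SJU+BU+S\,\tp B$, which simplifies to (\ref{normal}).
\end{proof}

\begin{remk}
The height $U-S=2(1+\tp BB)^{-1}$ is positive definite. By the monotonicity of the height proved in \cite{Ar}, the two graphs are the Green bundles at recurrent vectors. We only use their invariance.
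\end{remk}

\subsection{The case $k=1$: the cone of the planes}

We need Zak's theorem on tangencies \cite[Chapter I]{Za}: {\em if a smooth irreducible complex projective variety has codimension $j$ and lies in no hyperplane, then the set of the points where a given hyperplane is tangent to it has dimension at most $j-1$.}

We also use {\em polarization}: on a connected complex manifold, a function of $(z,z')$ that is holomorphic in $z$, antiholomorphic in $z'$ and zero on the diagonal is zero.

\begin{prop}\label{smallk}
If $k=1$, then $\dot B=0$ and $\dot\Rc=0$ on $\Oc$.
\end{prop}

\begin{proof}
If $\dot B=0$, then $U=\Delta$ is parallel, and so is $\Rc=1-\dot U-U^2$ on $\nu$. It is therefore enough to prove that $\dot B=0$ on a dense set. We extend $\dot B$ by zero on $L$.

Choose a local unit section $w(v)$ of $E$ and extend it homogeneously. Let $F_x\subset T_xM\otimes\C$ be the set of the vectors $z=v-iw(v)$, for $v$ in a small ball. Since $B^2=-1$, its tangent space is
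$$T_zF=\C z\oplus\mathsf T,\qquad\mathsf T=\ker(B-i)\subset\nu_\C.$$
So $F_x$ is a connected complex submanifold of dimension $n/2$, locally a cone, and $T_zF\oplus\overline{T_zF}=T_xM\otimes\C$. We write the formulas for $|v|=1$.

Let $P_x$ be the complex span of $F_x$. Any open piece of $F_x$ spans it. After restricting $x$ to an open set, $P$ is a smooth bundle, of rank $n/2+j$. With $N=P^\perp$, we have the Hermitian orthogonal splittings $T_xM\otimes\C=P\oplus\bar N=\bar P\oplus N$. For a section $Y$ of $P$ we write
$$\nabla_XY=\nabla^P_XY+\sigma_XY\in P\oplus\bar N.$$

\medskip
{\em Step 1: $\nabla^P$ preserves $F$.} Let $s_X(z)$ be the class modulo $T_zF$ of $\nabla_X\tilde z$, for any section $\tilde z$ of $F$ through $z$. We extend it complex linearly in $X$. It is holomorphic in $z$, being the normal velocity of a family of complex submanifolds. By (\ref{ode}), $s_X(z)=i\dot BX$. In particular $s_z(z)=s_{\bar z}(z)=0$. Polarization gives $s_X=0$ for $X\in\bar P$. As $\sigma_Xz=s_X(z)$ modulo $P$, we get
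\begin{equation}\label{sigma}
\sigma_X=0\quad(X\in\bar P),\qquad\sigma_zz=0,\qquad\sigma_ze=-\sigma_ez\quad(e\in T_zF).
\end{equation}

Let $a,b\in(T_zF)^\perp$. Their $\nu$-components, denoted by the same letters, lie in $\ker(\tp B+i)$. Since $\dot B$ anticommutes with $B$, we have $\la\dot BJa,b\ra=2i\la\dot Ba,b\ra$. But $\dot BJ=J\Sigma J$ is symmetric. Hence
\begin{equation}\label{sym}
\la s_a(z),b\ra=\la s_b(z),a\ra .
\end{equation}

We claim that $s_X(z)=\sigma_Xz$ modulo $T_zF$. We may assume that $X\in N$. We pair the difference with $(T_zF)^\perp=N\oplus((T_zF)^\perp\cap\bar P)$. On $N$ the pairing vanishes, because the difference lies in $P$. For $b$ in the second summand, $\la s_X(z),b\ra=\la s_b(z),X\ra=0$ and $\la\sigma_Xz,b\ra=0$. This proves the claim.

So the horizontal spaces of $\nabla^P$ are tangent to $F$. The curvature $R^P$ then takes its values in the Lie algebra
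$$\mathfrak k=\{A\in\mathfrak u(P_x):Az\in T_zF\text{ for all }z\in F_x\}.$$

\medskip
{\em Step 2: $F$ is homogeneous.} By the Gauss equation and (\ref{sigma}), the Hermitian operator $h=-R^P(z,\bar z)\in i\mathfrak k$ satisfies
$$\la hY,\bar Y\ra=-2i\la R(v,w)Y,\bar Y\ra+|\sigma_zY|^2,\qquad hz=|z|^2z.$$
Let $e\in\mathsf T$ and $a=\Sigma e$. Then $Ja=\dot Be$ lies in $\ker(B+i)$. Since $BJ=-J\,\tp B$, we have $\tp Ba=ia$. So $a$ is Hermitian orthogonal to $T_zF$, and $Ja=-2ia$ modulo $\mathsf T$. This gives
$$|\sigma_ze|=|\sigma_ez|=\mathrm{dist}(\dot Be,T_zF)=2|a|,\qquad-2i\la\Sigma J\Sigma e,\bar e\ra=-4|a|^2.$$
These two contributions cancel. As $\|B\Delta\|\leq\frac12$, formula (\ref{normal}) gives
$$\la he,\bar e\ra=-2i\la B\Delta e,\bar e\ra\leq|e|^2.$$
Now we differentiate $hz=|z|^2z$ along $F_x$ in the direction $e$. We get $(2-h)e\in i\mathfrak kz\subset T_zF$. So $h$ preserves $\mathsf T$, the map $2-h$ is invertible on $\mathsf T$, and $\mathsf T\subset\mathfrak kz$.

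Hence the orbit of $[z]$ under the connected group with Lie algebra $\mathfrak k$ coincides locally with the projectivization of $F_x$. If $A$ is central in $\mathfrak k$, then $\la Az,\bar z\ra/|z|^2$ is constant on this orbit, so $A$ is a scalar by polarization. The orbit is therefore an orbit of a compact semisimple group. It is a compact complex submanifold, hence a smooth projective variety. It spans $\mathbb P(P_x)$ and has codimension $j$.

\medskip
{\em Step 3: $\sigma=0$.} We may assume that $N\neq0$. For $Y\in P$, the bilinear form $(X,X')\mapsto\la\sigma_XY,X'\ra$ is defined on $(T_xM\otimes\C)/\bar P$. It is symmetric by (\ref{sym}). Define a linear form $c_X$ on $P$ by $c_X(Y)=\la\sigma_XY,X\ra$. For $z\in F_x$ and $e\in T_zF$, the relations (\ref{sigma}) give
$$c_z(e)=-\la\sigma_ez,z\ra=-\la\sigma_zz,e\ra=0.$$
The projection $F_x\to(T_xM\otimes\C)/\bar P$ is a submersion with fibers of dimension $j$, and $c_z$ is constant on each fiber. If $z\notin\bar P$, the fiber of $z$ embeds in the projective space. If moreover $c_z\neq0$, the hyperplane $\ker c_z$ is tangent to our variety along a set of dimension $j$. Zak's theorem forbids this.

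So $c_X=0$ on an open set of $X$, and $\sigma=0$ by symmetry. By step 1, $s=0$. For real $X$, the real vector $\dot BX$ then lies in $T_zF$, so it vanishes.
\end{proof}

\section{Proof of the rigidity theorem}

\begin{theo}{\bf\ref{main}}
Let $M$ be complete, connected and of finite volume. If $E(v)\neq0$ on a non-empty open set of unit vectors, then the universal cover of $M$ is a symmetric space of negative curvature.
\end{theo}

\begin{proof}
We rescale as in proposition~\ref{reduce}. By propositions~\ref{bigk} and \ref{smallk}, or trivially if $m=0$, the Jacobi operator is parallel along every geodesic of $\Oc$. Let $x\in\pi(\Oc)$. The polynomial identity $(\nabla_vR)(\cdot,v)v=0$ holds on an open subset of $T_xM$, hence on all of it. It is classical that this implies $\nabla R=0$ at $x$ \cite[Chapter 2]{Be}. So $\pi(\Oc)$ is locally symmetric.

Fix a geodesic $\gamma$ of $\Oc$ with $\dot\gamma(-t_i)\to\dot\gamma(0)$ for some $t_i\to+\infty$. Let $M_0$ be the simply connected symmetric space that is the local model along $\gamma$, and let $\gamma_0$ be the development of $\gamma$ in $M_0$. By analyticity, $-1$ is an eigenvalue of the Jacobi operator of every unit vector of $M_0$. On a maximal flat, the eigenvalues are, up to sign, the squares of finitely many linear forms. Hence $M_0$ has rank one and negative curvature.

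There is an $\varepsilon>0$ such that, for large $i$, the unit vectors at $\gamma(-t_i)$ making an angle less than $\varepsilon$ with $\dot\gamma(-t_i)$ belong to $\Oc$. Along their geodesics, the Jacobi equation is that of $M_0$. The exponential maps thus define a local isometry into $M$ from the open cone of angle $\varepsilon$ around $\dot\gamma_0(-t_i)$. Given $r>0$, this cone contains the ball $B(\gamma_0(0),r)$ for large $i$, and the image of this ball is $B(\gamma(0),r)$. So $M$ is everywhere locally isometric to $M_0$. Being complete, it is covered by $M_0$.
\end{proof}

\begin{proof}[Proof of corollary~\ref{coro}]
The first case is contained in the second one. There, $\ddot Y=Y$, so $Y=e^tw_++e^{-t}w_-$ with $w_\pm$ parallel. If $v=\dot\gamma(0)$ is recurrent, with return times $t_i\to+\infty$, a subsequence of $Y(t_i+t)/|Y(t_i)|$ converges to a field $e^{\pm t}w$ along $\gamma$, with $0\neq w\in E(v)$. The set $\{E\neq0\}$ is closed, so it contains every unit vector, and theorem~\ref{main} applies.
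\end{proof}

\end{document}
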